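\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\BB{\mathbb{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cR{\mathcal{R}}
\newcommand\frg{\mathfrak{g}}
\newcommand\frs{\mathfrak{s}}
\newcommand\fsl{\mathfrak{sl}}
\newcommand\SU{\mathrm{SU}}
\newcommand\PU{\mathrm{PU}}
\newcommand\SL{\mathrm{SL}}
\newcommand\GL{\mathrm{GL}}
\newcommand\PGL{\mathrm{PGL}}
\newcommand\Hom{\mathrm{Hom}}
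\newcommand\Sym{\mathrm{Sym}}

\begin{document}

\title[Deformations of complex hyperbolic lattices]{Deformations of complex hyperbolic lattices in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we construct non-rigid representations of lattices in $\SU(3,1)$. Firstly, for a non-uniform arithmetic lattice, we deform the standard embedding in $\SL_{18}(\CC)$ to discrete and faithful representations with Zariski dense image. Secondly, for a uniform arithmetic lattice, we construct a non-trivial family of representations in $\SL_{36}(\CC)$ whose very general member is faithful and Zariski dense. In particular, superrigidity fails for faithful representations in complex dimension three, over both archimedean and $p$-adic fields.
\end{abstract}
\maketitle

\section{Introduction}

Lattices in non-compact simple Lie groups are superrigid, except possibly in the real and complex hyperbolic cases. Many real hyperbolic lattices are very flexible, because they can be bent along totally geodesic hypersurfaces \cite{JM}. Complex hyperbolic space of dimension $n\geq 2$ has no such real hypersurfaces. There the classical counterexamples to superrigidity for arithmetic lattices, due to Mostow \cite{Mo80} for $n=2$ and extended by Deraux \cite{De} to $n=3$, are homomorphisms with infinite kernel. Here we study faithful representations in dimension three.

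\subsection{Deformations of the standard representation}
The following problem is formulated for uniform lattices by Kim, Klingler and Pansu \cite[\S1.1]{KKP}.

\begin{question}\label{Q1}
Let $\Gamma\subset\SU(n,1)$ be a lattice, with $n\geq2$, and let $j:\SU(n,1)\to G$ be an embedding of real algebraic groups. Does $j|_\Gamma$ have non-trivial deformations?
\end{question}

One may twist $j|_\Gamma$ by homomorphisms to the centralizer of $j$, and the published results mostly say that nothing else is possible. For uniform lattices and $G=\SU(m,1)$ this is due to Goldman--Millson \cite{GM} and Corlette \cite{Co}. Many other embeddings are treated in \cite{KKP,Kl,KZ}. For non-uniform lattices and $G=\SU(m,1)$, rigidity was proved by Burger--Iozzi and Koziarz--Maubon, see \cite{KM}. Our first result goes in the opposite direction.

\begin{Theorem}\label{main1}
There exist a non-uniform arithmetic lattice $\Gamma\subset \SU(3,1)$ and a holomorphic family of representations
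$$\rho_t:\Gamma\to \SL_{18}(\CC),\qquad |t|<1,$$
such that
\begin{enumerate}
\item $\rho_0$ is the standard embedding $\gamma\mapsto \mathrm{diag}(\gamma,I_{14})$;
\item every $\rho_t$ is faithful and has discrete image;
\item $\rho_t(\Gamma)$ is Zariski dense in $\SL_{18}(\CC)$ for every $t\neq0$.
\end{enumerate}
\end{Theorem}

\subsection{Superrigidity for faithful representations}
Baldi, Miller, Stover and Ullmo ask whether every faithful linear representation of an arithmetic lattice of simplest kind in $\PU(n,1)$ is \emph{rich} \cite[Question 1.16]{BMSU}. They observe that this would give a positive answer to

\begin{question}\label{Q2}
Let $\Gamma\subset \PU(n,1)$ be an arithmetic lattice of simplest kind, with $n\geq2$. Does every faithful, unbounded and Zariski dense representation of $\Gamma$ in a connected adjoint group over a local field extend to $\PU(n,1)$?
\end{question}

Our second result shows that the answer is negative for $n=3$, even for uniform lattices.

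\begin{Theorem}\label{main2}
There exist a torsion-free uniform arithmetic lattice $\Gamma\subset\SU(3,1)$ of simplest kind, and an irreducible algebraic family of representations $\Gamma\to\SL_{36}(\CC)$, whose very general member is faithful and Zariski dense. The image of this family in the character variety has dimension at least two.
\end{Theorem}

\begin{Corollary}\label{main3}
Let $\Gamma$ be as in Theorem \ref{main2}. For $k=\CC$, and for some finite extension $k$ of $\QQ_p$ for every prime $p$, there is a faithful, unbounded and Zariski dense representation $\Gamma\to\PGL_{36}(k)$. It does not extend continuously to $\PU(3,1)$.
\end{Corollary}

We know of no earlier lattice in $\SU(n,1)$ with $n\geq3$ having a faithful, non-rigid and Zariski dense representation in a simple group. Note however that we do not prove discreteness in Theorem \ref{main2}, and that we do not settle Question \ref{Q1} for uniform lattices.

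Our lattices are commensurable with the Deligne--Mostow lattices of weights $(3,3,3,1,1,1)/6$ and $(7,4,7,2,2,2)/12$. These are monodromy groups of integrals
$$\int t^{-\mu_0}(t-1)^{-\mu_1}\prod_{i=1}^3(t-z_i)^{-1/6}\,dt .$$
We replace the first two factors by a local system $W$ of higher rank on the thrice-punctured sphere. This is a form of the Long--Moody construction \cite{Lo} and of Katz's middle convolution \cite{Ka}, see also \cite{DW}. We show that the resulting braid group representation descends to the lattice when the local eigenvalues of $W$ lie in certain finite sets. For the two weights above, these sets have cardinalities $(3,3,3)$ and $(4,2,4)$, which is just enough for $W$ to move. The moduli spaces that appear are those studied by Crawley-Boevey--Shaw \cite{CBS} and Etingof--Oblomkov--Rains \cite{EOR}. The uniformizing representation is a summand of a special member of the family, and this is what gives faithfulness, density and discreteness.

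\subsection{Organization of the paper}
Section 2 constructs the families of local systems. In Section 3 we turn them into representations of lattices. Section 4 is about Zariski density and contains the proofs of Theorem \ref{main2} and Corollary \ref{main3}. In Section 5 we study the cusps and prove Theorem \ref{main1}.

\subsection{Notation and conventions}
We write $e(w)=\exp(2\pi i w)$ and $P=\PP^1\setminus\{0,1,\infty\}$. If $f$ is an invertible function, $f^w$ also denotes the rank one local system spanned by the determinations of $f^w$. For local systems $W,W'$, we write $\hom(W,W')$ for the dimension of the space of morphisms. Complex matrix groups carry the complex Zariski topology.

\section{Local systems on the thrice-punctured sphere}

\subsection{Admissible local systems}
We treat two cases in parallel. Case (a) leads to Theorem \ref{main1} and case (b) to Theorem \ref{main2}. In each case we fix sets of exponents $E_p$, weights $\mu_p\in E_p$ for $p=0,1,\infty$, and an integer $R$:
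$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c|c}
 & E_0=E_\infty & E_1 & (\mu_0,\mu_1,\mu_\infty) & R\\ \hline
\text{(a)} & \{0,\frac16,\frac12\} & \{0,\frac16,\frac12\} & (\frac12,\frac12,\frac12) & 6\\
\text{(b)} & \{0,\frac1{12},\frac4{12},\frac7{12}\} & \{0,\frac13\} & (\frac7{12},\frac13,\frac7{12}) & 12
\end{array}
$$
Put $k_p=|E_p|$. Then $\sum_p 1/k_p=1$ and
\begin{equation}\label{exponents}
\{w+\tfrac16 : w\in E_p,\ w\neq0\}=\{\tfrac1{k_p},\ldots,\tfrac{k_p-1}{k_p}\}.
\end{equation}

A local system $W$ of rank $r$ on $P$ is given by monodromy matrices with $A_0A_1A_\infty=1$. We set $T_0=A_0$, $T_1=A_1$ and $T_\infty=-A_\infty$.

\begin{definition}
We say that $W$ is \emph{admissible} if each $T_p$ is diagonalizable with eigenvalues in $e(E_p)$. Its \emph{type} is the collection $\beta=(m_{p,w})$, where $m_{p,w}$ is the multiplicity of $e(w)$ in $T_p$.
\end{definition}

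Subquotients of admissible local systems are admissible. Taking determinants, we get
\begin{equation}\label{det}
d(\beta):=\frac r2+\sum_{p,w}m_{p,w}\,w\ \in\ \ZZ .
\end{equation}
For types $\beta,\beta'$ of ranks $r,r'$, put $(\beta,\beta')=\sum m_{p,w}m'_{p,w}-rr'$ and
\begin{equation}\label{tits}
q(\beta)=\frac12(\beta,\beta)=\frac12\sum_{p,w}\Big(m_{p,w}-\frac r{k_p}\Big)^2 .
\end{equation}
This is a non-negative integer. It vanishes exactly on the multiples of one type $\delta$, which has rank $3$ in case (a) and rank $4$ in case (b). We have $d(\delta)=7/2$ and $d(\delta)=14/3$ respectively. So the smallest multiple of $\delta$ satisfying \eqref{det} is $\beta_0=2\delta$ in case (a) and $\beta_0=3\delta$ in case (b). It has rank $R$.

\begin{lemma}\label{ext}
Let $W',W''$ be admissible, of types $\beta',\beta''$ and ranks $r',r''$. The admissible block triangular triples with subobject $W'$ and quotient $W''$ form a vector space of dimension
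$$r'r''-(\beta',\beta'')+\hom(W',W'').$$
The split ones form a subspace of dimension $r'r''-\hom(W'',W')$.
\end{lemma}

\begin{proof}
Let $M=\Hom_\CC(W'',W')$, with monodromy operators $g_0,g_1,g_\infty$. An extension is given by a cocycle, that is, by $v_p\in M$ with $v_0+g_0v_1+g_0g_1v_\infty=0$. It is admissible if and only if $v_p\in(g_p-1)M$ for all $p$. So our space is the kernel of a map $\bigoplus_p(g_p-1)M\to M$. The source has dimension $3r'r''-\sum m'_{p,w}m''_{p,w}$. The cokernel is the space of coinvariants of $M$, of dimension $\hom(W',W'')$. This proves the first assertion. The split extensions are the coboundaries.
\end{proof}

In particular $(\beta',\beta'')\leq \hom(W',W'')+\hom(W'',W')$. Hence an irreducible admissible local system has $q\leq1$. We call it \emph{rigid} if $q=1$. In that case the lemma shows that it is the only irreducible local system of its type, and that its admissible self-extensions split. By the minimality of $\beta_0$, every irreducible admissible local system of rank less than $R$ is rigid.

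\subsection{The family}
Let $\cR\subset\GL_R^3$ be the variety of admissible triples of type $\beta_0$. It is defined over $\overline\QQ$. The next statement also follows from \cite{CBS}. We include the dimension count, which is modelled on \cite{CB01}.

\begin{proposition}\label{family}
Every irreducible component of $\cR$ has dimension at least $R^2+1$, and its general point is an irreducible local system.
\end{proposition}

\begin{proof}
The product of the three conjugacy classes has dimension $3R^2-\sum m_{p,w}^2=2R^2$. By \eqref{det}, the product $A_0A_1A_\infty$ takes values in $\SL_R$. This gives the lower bound.

For a type $\beta$ of rank $r$, let $\cN_\beta$ be the set of admissible triples of type $\beta$ whose composition factors are all rigid. The reducible locus of $\cR$ is $\cN_{\beta_0}$, so it suffices to prove that
\begin{equation}\label{nil}
\dim \cN_\beta\leq r^2-q(\beta).
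\end{equation}
We argue by induction on $r$. Given $W\in\cN_\beta$, choose an irreducible quotient $U$; there are finitely many possibilities up to isomorphism. Let $W'$ be the intersection of the kernels of all morphisms $W\to U$, so that $W''=W/W'\cong U^{m}$. Then $\hom(W',U)=0$. Otherwise $W$ would have a quotient which is an extension of $U^m$ by $U$, hence isomorphic to $U^{m+1}$, contrary to the definition of $W'$.

With the notation of Lemma \ref{ext}, the triple $W$ is determined by the following data:
\begin{itemize}
\item the subspace $W'\subset\CC^r$, with $r'r''$ parameters;
\item the triple on $W'$, with at most $r'^2-q(\beta')$ parameters by induction;
\item the triple on $W''$, with $r''^2-m^2=r''^2-q(\beta'')$ parameters;
\item the extension, with $r'r''-(\beta',\beta'')$ parameters.
\end{itemize}
The sum is $r^2-q(\beta)$, which proves \eqref{nil}.
\end{proof}

\subsection{A special member}
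Write $[w_0,w_1,w_\infty]$ for the rank one type with exponents $w_p$, and also for the corresponding local system when \eqref{det} holds. Put $S=[\mu_0,\mu_1,\mu_\infty]$. We now construct a point $W_0\in\cR$ having $S$ as a summand.

In case (a) we take
\begin{equation}\label{W0a}
W_0=S\oplus[\tfrac16,\tfrac16,\tfrac16]^{\oplus2}\oplus[\tfrac12,0,0]\oplus[0,\tfrac12,0]\oplus[0,0,\tfrac12].
\end{equation}

In case (b) we use the following consequence of \cite[Theorem 1.3]{CB04}.

\begin{theorem}[Crawley-Boevey]\label{CB}
Every non-zero type $\beta$ with $q(\beta)\leq1$ and $d(\beta)\in\ZZ$ is the type of an admissible local system.
\end{theorem}

Indeed, types correspond to dimension vectors for a star-shaped graph, here $\widetilde E_7$, whose Tits form is $q$. So $q(\beta)\leq1$ means that $\beta$ is a positive root. The cited theorem then gives matrices with product $1$ in the closures of the prescribed conjugacy classes, and these classes are closed.

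Let $S_1=[\frac1{12},\frac13,\frac1{12}]$. Let $S_2$ have rank $2$ and exponents $0,\frac13$ at each of the three points. Let $S_8$ have rank $8$, with all multiplicities at $0$ and $\infty$ equal to $2$, and with $m_{1,0}=5$, $m_{1,1/3}=3$. The last two types have $q=1$, and $d=2$ and $d=9$ respectively. So $S_2$ and $S_8$ exist, and
\begin{equation}\label{W0b}
W_0=S\oplus S_1\oplus S_2\oplus S_8
\end{equation}
has type $\beta_0$.

\begin{lemma}\label{irr8}
The local systems $S_2$ and $S_8$ are irreducible.
\end{lemma}

\begin{proof}
No rank one type with exponents in $\{0,\frac13\}$ satisfies \eqref{det}. This settles the case of $S_2$.

If $S_8$ is reducible, it has a rigid composition factor of rank $r<8$ whose type $\beta$ satisfies $m_{1,0}>m_{1,1/3}$. Consider the contributions of $p=0,1,\infty$ to the sum $2q(\beta)=2$ in \eqref{tits}.

If $r$ is even, the point $1$ contributes at least $2$, so the other points contribute $0$. Then $r=4$, $m_{1,1/3}=1$ and $d(\beta)=13/3$, which is impossible.

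If $r$ is odd, the contributions are at least $\frac34,\frac12,\frac34$, so equality holds. Therefore $\beta=k\delta+[w,0,w']$ with $k\in\{0,1\}$, or $\beta=k\delta-[w,\frac13,w']$ with $k\in\{1,2\}$. In all four cases, \eqref{det} requires $12(w+w')\equiv 6$ or $10$ modulo $12$. But the sums of two elements of $\{0,1,4,7\}$ are congruent to $0,1,2,4,5,7,8$ or $11$.
\end{proof}

\section{Representations of Deligne--Mostow lattices}

\subsection{Parabolic cohomology}
Let $\cC$ be the space of three-element subsets $z=\{z_1,z_2,z_3\}$ of $P$, and let $B=\pi_1(\cC)$. Put $f_z(t)=\prod_i(t-z_i)$. For any local system $W$ of rank $r$ on $P$, consider
$$\cL=W\otimes f_z(t)^{1/6}\qquad\text{on}\qquad\{(z,t)\in\cC\times P: t\notin z\}.$$
For fixed $z$, it has monodromy $T_p$ at $p=0,1,\infty$ and $e(\frac16)$ at each $z_i$. Let $j$ be the inclusion of $P\setminus z$ in $\PP^1$. The spaces $H^1(\PP^1,j_*\cL_z)$ form a local system on $\cC$. We denote its monodromy representation by
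$$h_W:B\to\GL(H(W)).$$

The space $H(W)$ is the quotient of the space of parabolic cocycles of $\pi_1(P\setminus z)$ by the coboundaries. Since $e(\frac16)\neq1$, the local system $\cL_z$ has neither invariants nor coinvariants. Counting as in Lemma \ref{ext}, we find
\begin{equation}\label{rank}
\dim H(W)=4r-\sum_p\dim\ker(T_p-1).
\end{equation}
Over $\cR$, the cocycles and the coboundaries have constant dimension. So the spaces $H(W)$ form an algebraic vector bundle on $\cR$ with an algebraic action of $B$, all defined over $\overline\QQ$. Its rank is $N=3R$, that is, $18$ in case (a) and $36$ in case (b).

\begin{proposition}\label{katz}
If $W$ is irreducible, so is $h_W$. If $W,W'$ are irreducible and $h_W\cong h_{W'}$, then $W\cong W'$.
\end{proposition}

\begin{proof}
Fix $z_2,z_3$ and let $z_1$ vary. On this curve, $H(W)$ is the middle convolution, with parameter $e(\frac16)$, of
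$$F=W\otimes(t-z_2)^{1/6}(t-z_3)^{1/6}.$$
The local system $F$ is irreducible and has non-trivial monodromy at two or more finite points. Middle convolution with a non-trivial parameter preserves this class of local systems, and is inverted by the convolution with the inverse parameter \cite[\S\S2.8, 2.9, 5.1]{Ka}. Both assertions follow.
\end{proof}

Suppose now that $W$ has rank one, and that the local monodromies of $\cL_z$ lie in a cyclotomic ring $\mathcal O$. Write the non-trivial ones as $e(\nu_1),\ldots,e(\nu_n)$ with $0<\nu_i<1$, and put $s=\sum\nu_i$. By \cite[\S2]{DM}, $h_W$ preserves an $\mathcal O$-lattice and a Hermitian form of signature
\begin{equation}\label{sign}
(n-1-s,\ s-1).
\end{equation}
Thus $h_W$ is unitary if $s=1$. If moreover $\mathcal O=\ZZ[e(\frac16)]$, then $h_W$ has finite image.

\subsection{Local monodromy}
We use the following loops in $\cC$, which are defined up to conjugacy. The loop $\sigma$ exchanges two nearby points by a half turn. The loop $\tau_p$ turns one point once around $p$, and $\eta_p$ turns all three points once around $p$. In each case the moving points are rotated rigidly inside a small closed disc $D$ that contains no other $z_i$. Let $D'$ be the closed complementary disc.

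The point $\infty$ can be exchanged with $0$. Indeed, putting $t'=1/t$ and $z_i'=1/z_i$, we have
\begin{equation}\label{inversion}
\cL=\big(W\otimes t'^{-1/2}\big)\otimes f_{z'}(t')^{1/6}\otimes f_z(0)^{1/6}.
\end{equation}
The first factor has monodromy $T_\infty$ at $t'=0$. The last factor is pulled back from $\cC$, has finite order, and does not depend on $W$.

\begin{lemma}\label{local}
Let $W$ be admissible of rank $r$.
\begin{enumerate}
\item We have $h_W(\sigma)^3=1$. The only eigenvalue of $h_W(\sigma)$ other than $1$ is a fixed primitive cube root of unity, of multiplicity $r$.
\item For $p=0,1$, we have $h_W(\tau_p)^{k_p}=1$, and $h_W(\tau_p)-1$ has rank at most $r$.
\item In case (b), we have $h_W(\eta_0)^{12}=1$.
\item The operator $h_W(\tau_\infty)^{k_\infty}$, and in case (b) also $h_W(\eta_\infty)^{12}$, is a scalar independent of $W$.
\end{enumerate}
For $W=S$, the exponents $3$, $k_p$ and $12$ are the exact orders in $\PGL(H(S))$.
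\end{lemma}

\begin{proof}
By \eqref{inversion} we may assume that the centre $p$ of $D$ is finite. Let $m$ be the number of moving points. On $D$, the local system $W$ is a direct sum of local systems $(t-p)^w$, with $w=0$ in the case of $\sigma$.

The monodromy of $\cL$ along $\partial D$ has eigenvalues $e(w+m/6)$. None of them is $1$: this is clear for $\sigma$, follows from \eqref{exponents} for $\tau_p$, and holds for $\eta_0$ in case (b) because $\frac12\notin E_0$. The Mayer--Vietoris sequence therefore gives a decomposition
$$H(W)=H^1(D,j_*\cL)\oplus H^1(D',j_*\cL),$$
which is stable under the monodromy of the loop.

The functions $((t-z_i)/(t-p))^{1/6}$, for $z_i\in D$, are single valued on $D'$ throughout the loop. So $\cL|_{D'}$ is constant along the loop, and the monodromy is trivial on the second summand.

On $D$, use the coordinate $x=e^{-i\theta}(t-p)$, where $\theta$ is the angle of rotation. The summand of $\cL$ with exponent $w$ becomes
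$$e^{i\theta(w+m/6)}\,x^w\prod_{i=1}^m(x-x_i)^{1/6},$$
with constant $x_i$. Its $H^1$ on $D$ has dimension $m$ if $w\neq0$, and $m-1$ if $w=0$. A full turn acts on it by $e(\pm(w+m/6))$, where the sign depends only on conventions. Together with \eqref{exponents}, this proves (2) and (3).

For $\sigma$ we have $x_2=-x_1$, and after the half turn we must also apply $x\mapsto-x$. This reverses the segment $[x_1,x_2]$, which spans the dual of $H^1$. The eigenvalue is thus $-e(\pm\frac16)$, which proves (1).

For $W=S$, both summands are non-zero. The eigenvalue on the first one has order $3$, $k_p$ or $12$ respectively.
\end{proof}

\subsection{Descent to the lattice}
Put $V=H(S)$ and $\Lambda=h_S(B)$. By \eqref{sign}, we have $\Lambda\subset\mathrm U(3,1)$. The weights $(\mu_0,\mu_1,\mu_\infty,\frac16,\frac16,\frac16)$ have sum $2$. For the pairs of weights with $\mu+\mu'<1$, the number $(1-\mu-\mu')^{-1}$ is
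\begin{itemize}
\item $3/2$ for two of the points $z_i$;
\item $k_p$ for the pair $(z_i,p)$;
\item $12$ for the pairs $(1,\infty)$ and $(1,0)$, which occur only in case (b).
\end{itemize}
So Mostow's half-integrality condition $\Sigma$INT holds. A partial sum of the weights equals $1$ only in case (a), for the partitions separating $\{p,z_1,z_2,z_3\}$ from the two other points. In this situation the results of \cite{DM,Mo86} read as follows; see also \cite{Th}.

\begin{theorem}[Deligne--Mostow, Mostow]\label{DM}
The image $\overline\Lambda$ of $\Lambda$ in $\PU(3,1)$ is a lattice. The period map from the universal cover of $\cC$ to the ball $\BB^3$ is a local biholomorphism. It identifies the space of stable configurations, modulo permutations of the $z_i$, with $\overline\Lambda\backslash\BB^3$. The complement of $\cC$ is the union of the divisors where one of the above pairs collides.

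In case (b) the quotient is compact. In case (a) its compactification by cusps is homeomorphic to $\Sym^3\PP^1$, and the cusps are the three points $3[p]$.
\end{theorem}

Both lattices are arithmetic of simplest kind. In case (a), $\Lambda$ preserves a Hermitian $\ZZ[e(\frac16)]$-lattice. In case (b), it preserves a Hermitian $\ZZ[e(\frac1{12})]$-lattice whose conjugate under $e(\frac1{12})\mapsto e(\frac7{12})$ corresponds to $S_1$, and so is definite by \eqref{sign}.

\begin{proposition}\label{descent}
For every admissible $W$, the representation $h_W$ factors through $h_S:B\to\Lambda$.
\end{proposition}

\begin{proof}
The preimage $\BB^\circ$ of $\cC$ in $\BB^3$ is an unramified covering of $\cC$ with group $\overline\Lambda$. Since the ball is simply connected, the kernel $\pi_1(\BB^\circ)$ of $B\to\overline\Lambda$ is normally generated by powers of meridians of the boundary divisors.

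These meridians are $\sigma$, the $\tau_p$, and in case (b) also $\eta_0$ and $\eta_\infty$. Here we use that, after rescaling $t$, the collision of $1$ with $\infty$ is the same as the convergence of all $z_i$ to $0$. By Lemma \ref{local}, the kernel acts on $H(W)$ through a scalar character $\nu$ that does not depend on $W$. If $h_S(\gamma)=1$, then $\gamma$ lies in the kernel and $\nu(\gamma)=1$. Hence $h_W(\gamma)=1$.
\end{proof}

From now on we regard $h_W$ as a representation of either $B$ or $\Lambda$. We shall also use that $\cC$ is the complement in $\Sym^3\CC=\CC^3$ of the discriminant and two transverse hyperplanes. It follows that $B^{\rm ab}$ is generated by $\sigma,\tau_0,\tau_1$, and that
\begin{equation}\label{abelian}
B/\langle\!\langle\sigma\rangle\!\rangle=\pi_1(\Sym^3P)=\ZZ\tau_0\oplus\ZZ\tau_1 .
\end{equation}

\section{Zariski density}

Fix an irreducible component $\cR_0$ of $\cR$ containing $W_0$. We call $W\in\cR_0(\CC)$ \emph{generic} if it lies in no proper closed subvariety defined over $\overline\QQ$. A very general point is generic.

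\subsection{Monodromy of the special member}
Write $H(W_0)=V\oplus V'$, according to \eqref{W0a} or \eqref{W0b}.

\begin{lemma}\label{special}
In case (a), $B$ acts on $V'$ through a finite group. In both cases, the Zariski closure $G_0$ of $h_{W_0}(B)$ contains $\SL(V)\times\{1_{V'}\}$.
\end{lemma}

\begin{proof}
By Borel density, the projection of $G_0$ to $\GL(V)$ contains $\SL(V)$. In case (a), every summand of $W_0$ other than $S$ has $s=1$ in \eqref{sign}, and both assertions follow.

In case (b), Lemma \ref{irr8}, Proposition \ref{katz} and \eqref{rank} show that $H(S_1)$, $H(S_2)$ and $H(S_8)$ are irreducible, of dimensions $4$, $5$ and $23$. So $G_0$ is reductive, and its Lie algebra has a unique simple ideal $\frs$ mapping isomorphically onto $\fsl(V)$. We have to show that $\frs$ acts trivially on $V'$.

The group $B$ normalizes $\frs$ and acts on it by the inner automorphisms $\mathrm{Ad}\,h_S(\gamma)$. Hence it preserves the $\frs$-isotypic components, and each $H(S_i)$ is isotypic. The non-trivial irreducible representations of $\fsl_4$ of dimension at most $23$ have dimensions $4,6,10,15$ and $20$. So $\frs$ acts trivially on $H(S_2)$ and $H(S_8)$. If it acted non-trivially on $H(S_1)$, then $h_{S_1}$ would be projectively equivalent to $h_S$ or to its dual. This is impossible, because $h_{S_1}$ is unitary and $\overline\Lambda$ is unbounded.
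\end{proof}

\subsection{Monodromy of the generic member}

\begin{theorem}\label{dense}
Let $W\in\cR_0$ be generic. Then $h_W$ is faithful on $\Lambda$, and the Zariski closure $G$ of its image contains $\SL_N(\CC)$.
\end{theorem}

\begin{proof}
The representation $h_{W_0}$ contains $V$, so it is faithful on $\Lambda$. For $\gamma\neq1$, the equation $h_W(\gamma)=1$ thus defines a proper $\overline\QQ$-subvariety of $\cR_0$. This proves the first assertion. For the second, put $H=H(W)$. By Propositions \ref{family} and \ref{katz}, $G$ acts irreducibly on $H$.

\emph{Step 1: a small torus.} Let $B^\circ\subset B$ be the preimage of the identity component $G^\circ$. Choose a basis of $H$ in which a maximal torus $T$ of $G^\circ$ is diagonal. Let $Z$ be the set of characteristic polynomials of elements of $T$. It is closed among the monic polynomials with non-zero constant term, being the image of $T$ under a finite map, and it is defined over $\QQ$.

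For $\gamma\in B^\circ$, the characteristic polynomial of $h_W(\gamma)$ lies in $Z$. Since $W$ is generic, the same holds for $h_{W_0}(\gamma)$, and hence for every element of $G_0^\circ$. By Lemma \ref{special}, the torus
$$T'=\{\mathrm{diag}(x_1,x_2,x_3,x_4,1,\ldots,1): x_1x_2x_3x_4=1\}$$
is contained in the union of the conjugates of $T$ by permutation matrices. As $T'$ is irreducible, we may reorder the basis $e_1,\ldots,e_N$ so that $T'\subset T$.

\emph{Step 2: $G^\circ$ is irreducible.} By Clifford theory, $B$ permutes the $G^\circ$-isotypic components of $H$ transitively. The element $h_W(\sigma)$ has order three and only two distinct eigenvalues, so it cannot permute three components cyclically. Hence the permutation action factors through the abelian group \eqref{abelian}.

In a transitive action of an abelian group, an element acting non-trivially has no fixed point, and it then has trace zero on $H$. But Lemma \ref{local} gives
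$$|\mathrm{tr}\,h_W(\tau_p)|\geq N-2R>0\qquad(p=0,1).$$
So there is only one isotypic component. It is irreducible, because the weight $x_1$ of $T'$ has multiplicity one.

\emph{Step 3: the Lie algebra.} Let $\frg$ be the Lie algebra of $G$. It is a sum of weight spaces for $T'$. Let $Y\in\frg$ be a weight vector with $Ye_1\notin\CC e_1$. Its weight is $x_1^{-1}$, or $x_jx_1^{-1}$ with $2\leq j\leq4$. Every element of $\mathfrak{gl}(H)$ with one of these weights has the form $v\otimes e_1^*$ with $e_1^*(v)=0$. Therefore
$$M:=\frg e_1=\CC e_1\oplus\{v\in\ker e_1^*: v\otimes e_1^*\in\frg\}.$$
For $v$ in the second summand and any $Y\in\frg$, we have
$$Yv=[Y,v\otimes e_1^*]\,e_1+e_1^*(Ye_1)\,v\in M .$$
So $M$ is stable under $\frg$, and $M=H$ by Step 2. Thus $\frg$ contains $e_i\otimes e_1^*$ for all $i>1$. The same argument for the dual representation shows that it contains $e_1\otimes e_i^*$ for all $i>1$. These matrices generate $\fsl_N$.
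\end{proof}

\subsection{Proofs of Theorem \ref{main2} and Corollary \ref{main3}}\label{Gamma}
The generators $\sigma,\tau_0,\tau_1$ of $B^{\rm ab}$ act with order dividing $12$. So $\det h_S$ and $\det h_W$ are characters of order dividing $12$, and the latter does not depend on $W\in\cR_0$. Choose a torsion-free normal subgroup $\Gamma\subset\Lambda$ of finite index in the kernel of both. In case (a), we also require that $\Gamma$ act trivially on $V'$.

Then $\Gamma$ is an arithmetic lattice in $\SU(3,1)$. Trivializing the bundle $H(W)$ on a Zariski neighbourhood of $W_0$ in $\cR_0$, we obtain an irreducible algebraic family
$$h_W:\Gamma\to\SL_N(\CC).$$
Its generic members are faithful and Zariski dense by Theorem \ref{dense}.

Suppose that $W$ is generic, that $W'$ is irreducible, and that $h_W|_\Gamma\cong h_{W'}|_\Gamma$. By Schur's lemma, $h_{W'}$ is a twist of $h_W$ by a character of $\Lambda/\Gamma$. Proposition \ref{katz} then leaves finitely many isomorphism classes for $W'$, each an orbit of dimension $R^2-1$. Since $\dim\cR_0\geq R^2+1$, the image of the family in the character variety has dimension at least two. In case (b) this proves Theorem \ref{main2}.

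In particular, for some $\gamma\in\Gamma$ the function $\mathrm{tr}\,h_W(\gamma)$ is not constant. Its value $x$ at a generic $W$ is transcendental. The matrix entries of $h_W(\Gamma)$ generate a finitely generated field $F$. Complete $x$ to a transcendence basis of $F$, and send this basis to algebraically independent elements of $\CC$ or $\QQ_p$ in such a way that $|x|>N$. This extends to an embedding of $F$ in a field $k$ as in Corollary \ref{main3}.

The resulting representation in $\SL_N(k)$ is faithful and Zariski dense. It is unbounded because $h_W(\gamma)$ has an eigenvalue of absolute value greater than one. These properties pass to $\PGL_N(k)$, as $\Gamma$ is torsion-free. Finally, no continuous homomorphism $\PU(3,1)\to\PGL_{36}(k)$ has Zariski dense image. This proves Corollary \ref{main3}. \qed

\section{Discreteness}

Until \S\ref{last} we are in case (a). For $W\in\cR_0$ near $W_0$, we identify $H(W)$ with $V\oplus V'$ as in \S\ref{Gamma}, and we write $h_0=h_{W_0}$.

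Fix $o\in\BB^3$. Give $V\oplus V'$ the orthogonal sum of the Hermitian norm on $V$ attached to $o$ and a $\Lambda$-invariant Hermitian norm on $V'$. We normalize the distance on $\BB^3$ so that
$$\|g\|:=\|h_0(g)\|=e^{\mathrm{dist}(o,go)}\qquad(g\in\Lambda).$$
The singular values of $h_0(g)$ are then $\|g\|,1,\ldots,1,\|g\|^{-1}$.

\subsection{The cusps}

\begin{lemma}\label{cusp}
The stabilizer in $\Lambda$ of any cusp has a finite index subgroup $\Pi$ such that
$$\sup_{g\in\Pi}\frac{\|h_W(g)-h_0(g)\|}{\|g\|}\longrightarrow0\qquad\text{as }W\to W_0 .$$
\end{lemma}

\begin{proof}
Consider the cusp $3[p]$. By \eqref{inversion} we may assume that $p$ is finite. Let $D$ be a small disc centred at $p$, and let $B_D$ be the fundamental group of the space of configurations inside $D\setminus\{p\}$. The intersection of a horoball with $\BB^\circ$ is connected. So, by Theorem \ref{DM}, the stabilizer of the cusp in $\overline\Lambda$ lies in the image of $B_D$, up to conjugacy.

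We have a $B_D$-equivariant exact sequence, with coefficients in $j_*\cL$:
$$H^0(\partial D)\to H(W)\to H^1(D)\oplus H^1(D')\to H^1(\partial D).$$
Let $F_1\subset F_2\subset H(W)$ be the image of $H^0(\partial D)$ and the kernel of the restriction to $\partial D$. As in Lemma \ref{local}, $B_D$ acts trivially on $H^*(\partial D)$ and on $H^1(D')$. So it acts trivially on $F_1$ and on $H(W)/F_2$. The quotient $F_2/F_1$ embeds in $K\oplus H^1(D')$, where
$$K=\ker\big(H^1(D)\to H^1(\partial D)\big).$$

Now $W|_D$ is a sum of local systems $(t-p)^w$ with $w\in\{0,\frac16,\frac12\}$. Applying the same exact sequence to these, we see that $K$ is a quotient of a sum of the spaces $H((t-p)^w)$. The corresponding weights in \eqref{sign} are
$$(1,1,1,3)/6,\qquad(1,1,1,1,2)/6,\qquad(3,1,1,1)/6 .$$
All have sum $1$, so the three monodromy groups are finite. Hence a finite index subgroup of $B_D$, independent of $W$, acts trivially on the three graded pieces of our filtration.

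We can therefore choose $\Pi$ to be a lattice in the Heisenberg group of the cusp, such that every $h_W|_\Pi$ factors through $A=\CC[\Pi]/I^3$. Here $I$ is the augmentation ideal. The algebra $A$ is finite dimensional, and the induced linear map $A\to\mathrm{End}(V\oplus V')$ depends continuously on $W$. An element $g\in\Pi$ of word length $\ell$ has norm $O(1+\ell^2)$ in $A$.

On the other hand, let $(\zeta,v)\in\CC^2\times\mathbb R$ be the Heisenberg coordinates of $g$. Then $\ell=O(1+|\zeta|+|v|^{1/2})$. In a basis of $V$ adapted to the cusp, $g$ has the matrix entry $-|\zeta|^2/2+iv$. Thus $1+\ell^2=O(\|g\|)$, and the lemma follows.
\end{proof}

\subsection{Stability}
The next argument is a form of the avalanche principle \cite{GS}. It is in the spirit of Weisman's relative stability theorem \cite{We}.

\begin{proposition}\label{proper}
For every $W\in\cR_0$ close enough to $W_0$, there is $C>0$ such that $\|h_W(\gamma)\|\geq C^{-1}\|\gamma\|^{1/2}$ for all $\gamma\in\Lambda$.
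\end{proposition}

\begin{proof}
Choose a $\Lambda$-invariant, locally finite family of open horoballs at the cusps, with disjoint closures and not containing $o$. Let $X$ be the complement of their union. Choose $\Delta>0$ such that every point of $X$ is within $\Delta$ of $\Lambda o$. Put $c=e^{-6\Delta}$ and $\varepsilon=c^2/64$, and choose $L$ with $e^{L-2\Delta}\geq1/\varepsilon$.

\emph{Step 1: factoring $\gamma$.} Put $x_0=o$. As long as $\mathrm{dist}(x_{i-1},\gamma o)\geq L$, let $x_i$ be the first point of the geodesic $[x_{i-1},\gamma o]$ that lies in $X$ and is at distance at least $L$ from $x_{i-1}$. Let $x_k$ be the last point obtained. Choose $\gamma_i\in\Lambda$ with $\gamma_0=1$ and $\mathrm{dist}(\gamma_io,x_i)\leq\Delta$, and put $g_i=\gamma_{i-1}^{-1}\gamma_i$. Then $\gamma=g_1\cdots g_k\,b$, where $b$ lies in a fixed finite set. The triangle inequality gives
\begin{equation}\label{nocancel}
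\|g_i\|\geq1/\varepsilon,\qquad \|g_ig_{i+1}\|\geq c\,\|g_i\|\,\|g_{i+1}\|.
\end{equation}

If $\mathrm{dist}(x_{i-1},x_i)=L$, then $g_i$ lies in a fixed finite set. Otherwise $x_i$ lies on the boundary of a horoball that is within $L$ of $x_{i-1}$. Then $g_i$ maps one of the finitely many horoballs within $L+\Delta$ of $o$ to one of these horoballs. So, independently of $\gamma$, all the $g_i$ lie in a finite union of sets $a\Pi a'$, with $a,a'\in\Lambda$ and $\Pi$ as in Lemma \ref{cusp}. By that lemma, for $W$ close enough to $W_0$ we always have
\begin{equation}\label{close}
\|h_W(g_i)-h_0(g_i)\|\leq\varepsilon\|g_i\|.
\end{equation}

\emph{Step 2: multiplying the factors.} By the first inequality in \eqref{nocancel}, $h_0(g_i)/\|g_i\|$ is within $\varepsilon$ of an operator $y\mapsto\langle y,v_i\rangle u_i$, where $u_i,v_i$ are unit vectors. The second inequality gives
$$|\langle u_{i+1},v_i\rangle|\geq c-2\varepsilon\geq c/2 .$$
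By \eqref{close}, $M_i=h_W(g_i)/\|g_i\|$ is within $2\varepsilon$ of the same operator.

Suppose that $|\langle y,v_i\rangle|\geq\frac c4|y|$. Then $M_iy=\langle y,v_i\rangle(u_i+u')$ with $|u'|\leq c/8$. It follows that $|M_iy|\geq\frac c8|y|$ and, if $i>1$, that
$$|\langle M_iy,v_{i-1}\rangle|\geq\tfrac c4|M_iy| .$$
Starting from $y=v_k$, and using $\|g_i\|\geq(8/c)^2$, we obtain
$$\|h_W(g_1\cdots g_k)\|\geq\prod_i\frac c8\|g_i\|\geq\prod_i\|g_i\|^{1/2}\geq\|g_1\cdots g_k\|^{1/2}.$$
The factor $b$ only affects the constant.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
Let $\Gamma$ be as in \S\ref{Gamma}. It acts trivially on $V'$, so $h_0|_\Gamma$ is the standard embedding.

The locus of $W\in\cR_0$ for which $\Gamma$ acts reducibly on $\fsl(H(W))$ is Zariski closed. It is a proper subset by Theorem \ref{dense}. Choose an irreducible curve in $\cR_0$ through $W_0$ that is not contained in this locus. Its normalization gives a small holomorphic disc $t\mapsto W_t$, centred at $W_0$, that meets the locus only at $t=0$. Put $\rho_t=h_{W_t}|_\Gamma$.

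After shrinking the disc, Proposition \ref{proper} shows that each $\rho_t$ has discrete image and finite kernel. It is faithful because $\Gamma$ is torsion-free. The Lie algebra of the Zariski closure of $\rho_t(\Gamma)$ is then a non-zero $\Gamma$-stable subspace of $\fsl_{18}$. For $t\neq0$ it must be all of $\fsl_{18}$. \qed

\subsection{Further questions}\label{last}
In case (b), the argument of this section would need control of the growth of the $23$-dimensional summand $H(S_8)$ relative to $V$, and we do not have it.

\begin{question}
Does the family of Theorem \ref{main2} contain discrete and faithful representations with Zariski dense image?
\end{question}

\begin{question}
Does Theorem \ref{main1} or Theorem \ref{main2} have an analogue in $\SU(n,1)$ for some $n\geq4$?
\end{question}

\end{document}
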